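# The Poisson–Dirichlet law for the loops of quantum spin systems on the cubic lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the macroscopic loops in the random loop representation of quantum spin systems on the $d$-dimensional torus, $d\ge3$, have Poisson–Dirichlet proportions. This holds at every temperature, for every integer loop weight $\theta\ge2$, throughout the reflection positive range $0\le u\le\frac12$. A local version holds for all $u$. For the spin-$\frac12$ XY model we also show that the total mass of these loops is deterministic and equals twice the spontaneous magnetisation. This proves Ueltschi's Poisson–Dirichlet conjecture in full for that model, and shows that its phase transition is continuous. The main tool is a de Finetti theorem for infinite trajectories.

## 1. Introduction and results

### The model

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L$ even, $V=L^d$, and $\mathbb T=\mathbb R/\mathbb Z$. Let $\rho$ be the Poisson process of *links* on $\{\text{edges}\}\times\mathbb T$, with *crosses* at intensity $\beta u$ and *bars* at intensity $\beta(1-u)$. A trajectory moves along the circles $\{x\}\times\mathbb T$ and jumps across each link it meets. It keeps its vertical direction at a cross and reverses it at a bar. With $\ell(\omega)$ the number of loops, set
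$$\mathbb P_L(d\omega)\propto\theta^{\ell(\omega)}\rho(d\omega).$$

For $\theta=2S+1$ this measure represents a quantum spin-$S$ Gibbs state [T, AN, U]. For $\theta=2$ the Hamiltonian is
$$H=-2\sum_{x\sim y}\big(S^1_xS^1_y+(2u-1)S^2_xS^2_y+S^3_xS^3_y\big).$$
The values $u=0,\frac12,1$ give the Heisenberg antiferromagnet (after a sublattice rotation), the XY model and the Heisenberg ferromagnet.

Let $p^L=(p^L_1\ge p^L_2\ge\cdots)$ be the loop lengths $|\gamma|$ divided by $V$. Put
$$\vartheta=\theta/2\quad\text{if }0<u<1,\qquad \vartheta=\theta\quad\text{if }u\in\{0,1\}.$$
Conjecture 2 of [U], which extends a conjecture of [GUW], states that $p^L$ converges to a constant multiple of a Poisson–Dirichlet sequence $\mathrm{PD}(\vartheta)$.

### Previous results

Macroscopic loops exist, in the sense that $\liminf_L\mathbb E\sum_i(p_i^L)^2>0$, for $u\le\frac12$ and large $\beta$ in the following cases [DLS, KLS, U]:

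- $\theta=2$ and $d\ge3$;
- $\theta=3$, with $d\ge5$, or with $d\ge3$ and $u$ near $\frac12$;
- any integer $\theta\ge2$, with $d$ large.

The Poisson–Dirichlet law is known on the complete graph for $\theta=1$ [Sc, BKLM], and for non-interacting spatial permutations [BeU]. Certain observables are known to agree with it for quantum spins on the complete graph [BFU] and for a wire model related to the classical XY model [BnU]. On $\mathbb Z^d$ there is numerical evidence [BBBU]. For $\theta=u=1$ and $d\ge5$, infinite cycles were constructed in [ES], where the limit law is listed as open.

To my knowledge, the limit law had not been identified for any of these quantum systems in finite dimension.

### New results

Let $B_R=[-R,R]^d\cap\mathbb Z^d$. Let $n_R(\gamma)$ be the fraction of $B_R\times\mathbb T$ covered by $\gamma$, and let $p^{L,R}$ list these fractions in decreasing order. The symbol $\Rightarrow$ denotes convergence in law in $\ell^2$.

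**Theorem 1.** *Let $d\ge3$, $\theta\in\{2,3,\dots\}$, $u\in[0,1]$ and $\beta>0$. Every sequence of even $L\to\infty$ has a subsequence along which $\mathbb P_L$ converges locally and the following hold. Here $\nu$ is the density of infinite trajectories in the limit, and $W\sim\mathrm{PD}(\vartheta)$ is independent of $\nu$.*

*(a) $p^{L,R}\Rightarrow\nu W$ as $L\to\infty$ and then $R\to\infty$.*

*(b) If $u\le\frac12$, then $p^L\Rightarrow\nu W$.*

For $\theta=2$, let $m^*(\beta)$ be the spontaneous magnetisation, that is, the right derivative at $h=0$ of
$$\psi(h)=\lim_L(\beta V)^{-1}\log\operatorname{Tr}e^{-\beta(H-h\sum_xS_x^3)}.$$

**Theorem 2 (XY model).** *Let $d\ge3$, $\theta=2$ and $u=\frac12$. For every $\beta>0$, along all even $L$,*
$$p^L\Rightarrow2m^*(\beta)\,W,\qquad W\sim\mathrm{PD}(1).$$
*Moreover, $m^*$ is continuous on $(0,\infty)$. In particular it vanishes at the critical point.*

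The analogous continuity statement for the Ising model is in [ADS, R].

**Corollary 3.** *Let $d\ge3$ and $u\le\frac12$.*

*(i) Let $\theta=2$ and suppose that macroscopic loops exist. Then $(p_i^L/p_1^L)_i$ converges in finite-dimensional distributions to $(W_i/W_1)_i$, along all even $L$. In particular, the Heisenberg antiferromagnet has $\mathrm{PD}(2)$ proportions.*

*(ii) Consider the spin-1 Hamiltonian $-\sum_{x\sim y}\big(u\,\vec S_x\cdot\vec S_y+(\vec S_x\cdot\vec S_y)^2\big)$ with $u>0$. Along the subsequences of Theorem 1, the law of $V^{-1}\sum_x\big((S^3_x)^2-\frac23\big)$ converges to that of $\nu(\frac13-v_3^2)$, with $v$ independent and uniform on $\mathbb S^2$.*

Part (ii) is the planar nematic law predicted in [CMUW].

**What is not proved.** Outside the XY model, I do not show that $\nu$ is deterministic or independent of the subsequence. For $u>\frac12$, only the local law (a) is obtained. The case $\theta=1$ and non-integer $\theta$ are not covered.

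### Method and external inputs

The split–merge heuristic of [GUW, U] assumes that two long loops touch at a rate proportional to the product of their lengths. We derive this from Theorem 7: every stationary labelling of the infinite trajectories is conditionally i.i.d.

Its proof borrows the idea of the Lanford–Ruelle variational principle [LR] and that of indistinguishability [LS]; see [EPT] for indistinguishability of interchange cycles. The new step is to prove indistinguishability *after revealing the labels of a random subset of the trajectories*. Theorem 2 combines this step with the swapping of paths between two replicas, in the spirit of [Sh, CSW].

Let $\kappa_L(x)$ be the probability that $(0,0)$ and $(x,0)$ lie on the same loop. Besides the loop representation, we use the infrared bound [U, Proposition 5.7 and Lemma 5.8]: for $u\le\frac12$, integer $\theta\ge2$ and $k\ne0$,
$$\hat\kappa_L(k)\le C/\varepsilon(k),\qquad \varepsilon(k)=2\sum_i(1-\cos k_i),\tag{1}$$
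where $C$ is independent of $L$ and locally bounded in $\beta$. Standard facts about $\mathrm{PD}(\vartheta)$ are in [P]. Two further inputs, needed only for Corollary 3, are stated in Section 7.

## 2. Stationary link processes

We work on $\mathbb Z^d$. Configurations have finitely many links per edge, all at distinct times, and use only link types of positive intensity.

A *segment* is a maximal link-free interval of a circle $\{x\}\times\mathbb T$. A trajectory is either a finite loop or a bi-infinite *strand*. A strand has two *ends*, which are its half-strands up to finite initial parts. Every end eventually leaves any finite box. So a change inside a box can alter how ends are paired, but not the ends themselves.

For a box $B$, let $\omega_B$ be the links on edges inside $B$, and let $\rho_B$ be the corresponding Poisson law. A *boundary link* has exactly one endpoint in $B$. Cutting at the $N$ boundary links divides $B\times\mathbb T$ into *pieces*: the loops contained in $B$, and exactly $N$ arcs.

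A stationary link process has *finite energy* if the following holds for some $C$. For each finite edge set $F$, the conditional law of the links $\xi$ on $F$, given all other links, has density between $C^{-|F|-|\xi|}$ and $C^{|F|+|\xi|}$ with respect to $\rho$. The process is *thin* if
$$\lim_{R\to\infty}\mathbb E\sum_\gamma n_R(\gamma)^2=0,$$
where the sum is over all trajectories. We need two simple facts.

**(F1)** Invariant events agree a.s. with tail events. Hence statements about conditional laws in finite regions pass to almost every ergodic component. Thinness does too, because the limit defining it always exists: give the trajectories independent signs and apply the mean ergodic theorem.

**(F2)** A thin process has either no strands or infinitely many, and
$$|B_R|^{-2}\sum_{x,y\in B_R}\mathbb P(\text{some trajectory visits both }x\text{ and }y)\to0.$$
Indeed, such a trajectory spends length at least $\delta$ at both sites, unless one of them has a segment shorter than $\delta$. It follows that attaching i.i.d. marks to the trajectories of a thin process preserves ergodicity, because the conditional variance of a spatial average of a bounded local function tends to zero.

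### Transferring local inequalities

A *local kernel* is a sub-Markov kernel that reads and changes only finitely many coordinates. Write $\Gamma_x$ for the translates of such a kernel $\Gamma$.

**Lemma 4.** *Let $\mathbb P$ be stationary and let $\Gamma$ be a local kernel. Suppose that for large $n$ there are probability measures $\mathbb Q_n$ such that*

*(i) $\mathbb Q_n\Gamma_x\le\mathbb Q_n$ for all $x\in B_{n/2}$;*

*(ii) $\mathbb P(A)\le e^{o(n^d)}\mathbb Q_n(A)+o(1)$, uniformly over events $A$ determined in $B_{n-1}$.*

*Then $\mathbb P\Gamma\le\mathbb P$.*

*Proof.* Let $0\le F\le1$ be local. Take translates $D_1,\dots,D_m$ of $F-\Gamma F$ by $m\asymp n^d$ points $x_i\in B_{n/2}$. Choose the points so far apart that $\Gamma_{x_i}$ does not affect $D_j$ for $j\ne i$.

By (i), $\mathbb Q_n[D_i\mid D_1,\dots,D_{i-1}]\ge0$. Azuma's inequality gives
$$\mathbb Q_n\Big(\sum_iD_i\le-\delta m\Big)\le e^{-\delta^2m/2}.$$
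By (ii), the $\mathbb P$-probability of this event tends to zero. Stationarity then gives $\mathbb E(F-\Gamma F)\ge-\delta$. Let $\delta\to0$ and apply the monotone class theorem. ∎

In each application we check that $\mathbb P\le C^N\mathbb Q_n$, where $N$ counts the boundary links of $B_n$. This implies (ii), since $\mathbb EN=O(n^{d-1})$.

A *decorated* configuration assigns to each segment one of finitely many values, subject to a fixed rule at each link. An example is a colouring that is constant along trajectories. A *modification in $B$* replaces $\omega_B$ and the decorations on $B$, respecting the rule.

A decorated process is *tolerant* if for each box $B$ there is $c>0$ such that its conditional law in $B$, given the rest, dominates
$$c^{1+M}\,\rho_B\otimes(\text{counting measure on valid decorations}).\tag{2}$$
Here $M$ is the number of links touching $B$. For small $c$, (2) is a local kernel. So Lemma 4 gives tolerance whenever measures $\mathbb Q_n$ satisfying (ii) obey the same lower bound, uniformly in $n$ and in the translate of $B$.

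An almost sure property of a tolerant process persists under almost every modification. Small shifts of link times do not change the pairing of ends. Hence:

**(T)** *If a property of the ends and their pairing holds a.s. for a tolerant process, then a.s. it holds after every modification.*

### Invariant quantities can be read from one end

**Lemma 5.** *Let $X$ be a stationary decorated process with finite link intensity. Let $\varphi$ be a bounded, translation-covariant function of $X$ and a directed strand. Then there is a function $\varphi^*$ of ends, unaffected by modifications, such that a.s. the value of $\varphi$ on each directed strand equals the value of $\varphi^*$ on its forward end.*

*Proof.* Consider the finite measure
$$\hat{\mathbb P}=\mathbb E\sum_{s}\delta_{(X,s)},$$
where $s$ ranges over the directed segments at the origin. Passing to the next directed segment is a covariant bijection. So this step, followed by recentring, preserves $\hat{\mathbb P}$.

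Extend $\varphi$ by zero to finite loops. It is then an invariant function for this map. Choose bounded local $F_j$ with $\sum_j\|F_j-\varphi\|_{L^1(\hat{\mathbb P})}<\infty$. Their Birkhoff limits are at least as close to $\varphi$ in $L^1$. Thus, almost everywhere,
$$\varphi=\lim_j\lim_n\frac1n\sum_{i=1}^nF_j(X,s_i),$$
where $s_1,s_2,\dots$ are the successive segments. Define $\varphi^*$ by this formula with upper limits. A modification changes only finitely many terms of each inner sum. ∎

### Surgery

An edge is *idle* if no link touches either endpoint. Under finite energy there are a.s. infinitely many idle edges.

**Lemma 6.** *Let $\gamma\ne\gamma'$ be strands in a configuration with two disjoint idle edges. One can add finitely many links so that each end of $\gamma$ becomes paired with an end of $\gamma'$. All other trajectories, apart from those on the four idle sites, only acquire finite detours. If $0<u<1$, both such pairings can be obtained.*

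*Proof.* Call the idle edges $ab$ and $vw$, with $v$ even. We first show that the lines at two sites of equal parity, other than $a$ and $b$, can be transposed within an arbitrarily short time window. If $u>0$, write the transposition as a product of nearest-neighbour crosses.

With bars only, place successive bars on edges $e_0,\dots,e_k$, where $e_0=e_k=ab$ and consecutive edges share exactly one vertex. A step from $yz$ to $yx$ moves the line at $x$ to $z$. Indeed, that line crosses the new bar, descends at $y$, crosses the old bar and rises at $z$. The whole sequence therefore acts as a bar on $ab$ together with a permutation of the other lines. Retracing a step undoes it.

If $x,x',z$ are distinct neighbours of $y$, the steps
$$yz\to yx\to yx'\to yz$$
transpose the lines at $x$ and $x'$. For $x,x'\notin\{a,b\}$, we can travel from $ab$ to $yz$ and back in the connected graph $\mathbb Z^d\setminus\{x,x'\}$. This realises the transposition $(x\,x')$. Since $\mathbb Z^d\setminus\{a,b\}$ is connected, these transpositions generate all the required ones.

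Now choose $(x,t)\in\gamma$ with $x$ even and $(x',t')\in\gamma'$ with $x'$ odd, at distinct generic times. On $vw$ place either

- two crosses whose times separate $t$ from $t'$, or
- two bars whose times do not separate them.

In both cases one finite loop passes through $(v,t)$ and $(w,t')$. Its vertical directions at these points are equal in the first case and opposite in the second.

Transpose $x$ and $v$ at time $t$, and transpose $x'$ and $w$ at time $t'$. The half of $\gamma$ below $(x,t)$ is then joined to the half of $\gamma'$ above $(x',t')$ in the first case, and to the half below it in the second. ∎

## 3. A de Finetti theorem for strands

**Theorem 7.** *Let $\omega$ be thin, with finite energy and strand density $\nu>0$. Suppose that each strand $\gamma$ carries a label $Y_\gamma\in[0,1]$, and that $(\omega,Y)$ is stationary and ergodic. Then, given $\omega$, the labels are i.i.d. with a deterministic law $\lambda$.*

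*Proof.* Let $\lambda$ be the law of the label at a uniform point of $\{0\}\times\mathbb T$, given that this point lies on a strand. Fix $k\ge1$, functions $f_1,\dots,f_{k-1}\ge0$ with $f=\sum_j f_j\le\frac12$, and a bounded $g$ with $\lambda(g)=0$.

Independently, give each strand $\gamma$ colour $j<k$ with probability $f_j(Y_\gamma)$, and colour it white otherwise. Give each finite loop a uniform colour among these $k$ colours. Let $X$ be the coloured configuration, without the labels.

*The process $X$ is tolerant.* Define $\mathbb Q_n$ by keeping the law of $\omega$ and colouring all pieces of $B_n$ independently and uniformly. Under $\mathbb P$ the closed pieces are already coloured in this way, so $\mathbb P\le k^N\mathbb Q_n$ on $B_n$.

Under $\mathbb Q_n$, the conditional density in a box $B$ is proportional to the conditional density of $\omega_B$ times $k^{-\#\text{pieces}}$. Each link changes the number of pieces by at most one, and $B$ has at most $k^{|B|+2M}$ colourings. Finite energy therefore gives the lower bound (2), uniformly. Lemma 4 applies.

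*White strands are indistinguishable given $X$.* For a white strand set
$$\varphi(\gamma)=\mathbb E\Big[\frac{g(Y_\gamma)}{1-f(Y_\gamma)}\,\Big|\,X\Big].$$
By Lemma 5, a.s. $\varphi^*$ agrees on the two ends of each white strand. Apply Lemma 6 to any two white strands, colouring the auxiliary loops white. This is a valid modification, and it joins an end of one strand to an end of the other. By (T), $\varphi$ takes the same value on all white strands.

By (F2) the system is ergodic, so this value is a constant $c$. Integrating over the points of $\{0\}\times\mathbb T$ on white strands gives $c\,\nu\lambda(1-f)=\nu\lambda(g)=0$. Thus $c=0$.

*Conclusion.* Let $\gamma_1,\dots,\gamma_k$ be distinct strands chosen as functions of $\omega$. Let $A$ be the event that $\gamma_j$ has colour $j$ for each $j<k$ and that $\gamma_k$ is white. Since $A$ is determined by $X$,
$$\mathbb E\Big[g(Y_{\gamma_k})\prod_{j<k}f_j(Y_{\gamma_j})\,\Big|\,\omega\Big]=\mathbb E\big[1_A\,\varphi(\gamma_k)\mid\omega\big]=0.$$
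Induction on $k$ completes the proof. ∎

## 4. Limits of the torus measures are thin

Let $\theta\ge2$ be an integer. Throughout Sections 4 and 5 we allow $\beta=\beta_L$ to depend on $L$, provided it converges to a positive finite limit.

Adding a link changes $\ell$ by at most one. So $\mathbb P_L$ satisfies the finite energy bounds uniformly in $L$. Along with $\omega$, record the equivalence relation $\sim$ on segments given by "lies on the same torus loop". In a fixed box this is a finite amount of additional data, so $(\omega,\sim)$ converges locally in law along a subsequence.

The limit is invariant under translations and rotations of time, and $\omega$ has finite energy. Each finite loop is a class of $\sim$. Every other class is a union of strands.

**Proposition 8.** *The limit $\omega$ is thin.*

*Proof.* For a function $c$ on sites and $a\subset\mathbb Z^d\times\mathbb T$, write $c(a)=\sum_{x:(x,0)\in a}c_x$.

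*A cutting inequality.* Let $Z$ be a finite set of sites, and let $c$ be real, finitely supported and zero on $Z$. Let $J_z$ be the all-ones $\theta\times\theta$ matrix at site $z$, in the eigenbasis of $S^3$. Put $J=\prod_{z\in Z}J_z$ and $O=\sum_xc_xS^3_x$. Then $0\le J\le\theta^{|Z|}$, and $J$ commutes with $O$. In the quantum Gibbs state,
$$\langle JO^2\rangle=\langle OJO\rangle\le\theta^{|Z|}\langle O^2\rangle.$$

In the loop expansion, $J$ cuts the loops at $Z\times\{0\}$, and each resulting component carries an independent uniform spin. Cutting cannot decrease the number of components, so it cannot decrease the weight of $\omega$. Passing to the limit gives
$$\mathbb E\sum_{a\text{ finite}}c(a)^2\le\theta^{|Z|}\sum_{x,y}c_xc_y\kappa(x-y).\tag{3}$$
Here $a$ ranges over the finite components after cutting, and $\kappa=\lim\kappa_L$ is positive definite. Let $\sigma$ be its spectral measure.

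*Densities.* Let $\chi_R$ be the uniform probability on $B_R$. Apply the mean ergodic theorem to independent signs on the trajectories. It gives translation-covariant densities $f_\gamma$ with
$$\mathbb E\sum_\gamma(\chi_R(\gamma)-f_\gamma)^2\to0.$$
Write $\gamma(x)$ for the trajectory through $(x,0)$. Suppose, for a contradiction, that $\mathbb P(f_{\gamma(0)}>2\epsilon)=3\delta>0$ for some $\epsilon>0$.

Choose independent uniform sites $z_0,\dots,z_k$ of $B_{R'}$ and cut at $Z=\{z_1,\dots,z_k\}$. Let $a$ be the component of $(z_0,0)$, and let $G=\{f_{\gamma(z_0)}>2\epsilon\}$. The following three estimates hold up to errors that vanish as $R'\to\infty$.

1. $\mathbb P(G,\ a\text{ infinite})\le2/(k\epsilon)$. If $j$ of the $k+1$ points lie on $\gamma(z_0)$, exchangeability shows that $z_0$ is first or last among them with probability at most $2/j$. Moreover $j-1$ is binomial, with success probability larger than $\epsilon$ on $G$.
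2. $\mathbb P(\chi_{R'}(a)>\epsilon)\le2/(k\epsilon)$. A further uniform point lies in $a$ only if it is adjacent to $z_0$ among the marked points on their trajectory. By exchangeability this has probability at most $2/(k+1)$. Now use Markov's inequality.
3. For large fixed $R$, the probability that $G$ occurs and $\chi_R(\cdot-z_0)$ gives $a$ mass at most $2\epsilon$ is less than $\delta$. This holds because the cuts miss the finite part of $\gamma(z_0)$ that connects its visits to $z_0+B_R$.

Fix $k>4/(\epsilon\delta)$ and take $c=(\chi_R(\cdot-z_0)-\chi_{R'})1_{Z^c}$. With probability at least $\delta-o(1)$, the component $a$ is finite and $c(a)>\epsilon$. Average (3) over the marked points and let $R'\to\infty$. This gives
$$\delta\epsilon^2\le\theta^k\int_{q\ne0}|\hat\chi_R(q)|^2\,\sigma(dq).$$
The right side tends to zero as $R\to\infty$, a contradiction.

Hence $\mathbb E\sum_\gamma\chi_R(\gamma)^2\to0$. Averaging over time and using Jensen's inequality gives thinness. ∎

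## 5. Proof of Theorem 1

### The masses of the classes

Give the classes of $\sim$ independent uniform labels in $[0,1]$. Let $\mathcal I$ be the invariant $\sigma$-field of the labelled process. By (F1), Proposition 8 and Theorem 7, the strand labels are i.i.d. given $(\omega,\mathcal I)$, with an $\mathcal I$-measurable law $\lambda$.

Let $p_1\ge p_2\ge\cdots$ be the sizes of the atoms of $\nu\lambda$, and let $p_0=\nu-\sum_{i\ge1}p_i$. For a class $\mathcal C$ of strands with label $y$, put $w(\mathcal C)=\lambda(\{y\})$. For a finite loop put $w=0$. Let $\nu_R$ be the fraction of $B_R\times\mathbb T$ covered by strands. A variance computation gives
$$\mathbb E\Big[\sum_{\mathcal C}\big(n_R(\mathcal C)-\nu_Rw(\mathcal C)\big)^2\,\Big|\,\omega,\mathcal I\Big]\le\sum_\gamma n_R(\gamma)^2.\tag{4}$$

We have $\nu_R\to\nu$, and sorting is a contraction in $\ell^2$. Therefore $p^{L,R}\Rightarrow(p_i)_{i\ge1}$ as $L\to\infty$ and then $R\to\infty$. It remains to identify this limit.

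### An exact identity at contacts

A *location* is a pair $z=(e,t)$, where $e$ is one of the $d$ edges $\{0,e_i\}$. Its state is empty, cross or bar. The state joins the four vertical legs at $z$ into two *passages*.

Let $\mathsf c_\omega$ be Lebesgue measure on locations, plus mass $1/(\beta u)$ at each cross and mass $1/(\beta(1-u))$ at each bar. By the Mecke formula,
$$\mathbb E_L\int F(\omega,z)\,\mathsf c_\omega(dz)=\text{const}\cdot\int\rho(d\omega)\int dz\sum_s\theta^{\ell(\omega^{z,s})}F(\omega^{z,s},z),$$
where $s$ ranges over the allowed states and $\omega^{z,s}$ has state $s$ at $z$.

The rest of the torus configuration pairs the four legs in some way.

- If $0<u<1$, exactly one of the three states gives two loops through $z$. The other two give one loop.
- If $u=1$, orient all circles upwards. If $u=0$, orient them up on even sites and down on odd sites. In both cases only two pairings respect the orientation, and these are the two allowed states. One gives two loops and the other gives one.

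Consequently, if $F$ does not depend on the state at $z$,
$$\mathbb E_L\int F\,1_{\{\text{passages on different loops}\}}\,d\mathsf c=\vartheta\,\mathbb E_L\int F\,1_{\{\text{passages on the same loop}\}}\,d\mathsf c.\tag{5}$$

Apply this to $F=\Psi\,1_{A_r}\,G(m,q_2,\dots,q_k)$, where:

- $\Psi$ is a bounded, continuous, local function of the links off the $d$ chosen edges;
- $A_r$ is the event that each of the four arms leaving $z$ crosses $r$ links before returning to $z$;
- $m$ is the total $n_R$-mass of the one or two loops through $z$;
- $q_j=\sum n_R(\gamma)^j$, summed over the other loops;
- $G$ is continuous.

Let $L\to\infty$ in (5). The integrals are almost surely continuous local functions of $(\omega,\sim)$, and they are uniformly integrable. So (5) holds in the limit, with classes in place of loops. By approximation it extends to all bounded measurable $\Psi$ that do not depend on the chosen edges. By (F1), this includes all bounded invariant functions of $\omega$.

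Next let $r\to\infty$. The events $A_r$ decrease to the event $A_\infty$ that the two passages lie on *distinct strands*. Finally let $R\to\infty$, using (4).

Set $\alpha=\mathbb E[\mathsf c_\omega(A_\infty)\mid\mathcal I]$. By the ergodic theorem, $\alpha$ is an invariant function of $\omega$ alone.

We claim that $\alpha>0$ a.s. on $\{\nu>0\}$. Add the links of Lemma 6 one at a time. The first link that changes the pairing of ends must join two distinct strands. Just before it is added, these strands are adjacent during a time interval. By finite energy, such an adjacency has positive probability in each ergodic component with $\nu>0$. This proves the claim.

On $A_\infty$, the labels of the two passages are independent with law $\lambda$, given $(\omega,\mathcal I)$. Take $\Psi=b(\nu)\nu^2/\alpha$ on $\{\nu>0\}$, with $b$ bounded; this is justified by truncation. We obtain
$$\begin{aligned}\mathbb E\Big[\sum_{i\ne j}p_ip_jG(p_i+p_j,q^{ij})&+2p_0\sum_ip_iG(p_i,q^i)+p_0^2G(0,q)\,\Big|\,\nu\Big]\\&=\vartheta\,\mathbb E\Big[\sum_ip_i^2G(p_i,q^i)\,\Big|\,\nu\Big].\end{aligned}\tag{6}$$
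Here $i,j\ge1$. The vector $q$ lists the power sums of $(p_l)_{l\ge1}$ of orders $2,\dots,k$, and superscripts indicate omitted indices.

### Solving the identity

Take $G=(1-m/\epsilon)_+$. The right side of (6) is at most $\vartheta\epsilon$, and the left side is at least $\mathbb E[p_0^2\mid\nu]$. Hence $p_0=0$ a.s.

On $\{\nu>0\}$ put $W_i=p_i/\nu$, so that $\sum_iW_i=1$. For positive integers $n_1,\dots,n_l$ define
$$\phi(n_1,\dots,n_l)=\mathbb E\Big[\sum_{i_1,\dots,i_l\text{ distinct}}W_{i_1}^{n_1}\cdots W_{i_l}^{n_l}\,\Big|\,\nu\Big].$$

A sum of monomials over distinct remaining indices is a polynomial in $q_1=\nu-m,q_2,q_3,\dots$. So in (6) we may take $G$ to be $m^{n_1-2}$ times such a sum. For $n_1\ge2$ this gives
$$\vartheta\,\phi(n_1,n_2,\dots,n_l)=\sum_{a=1}^{n_1-1}\binom{n_1-2}{a-1}\phi(a,n_1-a,n_2,\dots,n_l).$$
Put $n=\sum_jn_j$. Downward induction on $l$ yields
$$\phi(n_1,\dots,n_l)=\phi(\underbrace{1,\dots,1}_n)\,\vartheta^{\,l-n}\prod_j(n_j-1)!.$$
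These numbers sum to one over the set partitions of $\{1,\dots,n\}$. Therefore
$$\phi(n_1,\dots,n_l)=\frac{\vartheta^l\prod_j(n_j-1)!}{\vartheta(\vartheta+1)\cdots(\vartheta+n-1)}.$$
This is the Ewens sampling formula, which characterises $\mathrm{PD}(\vartheta)$ [P]. It does not depend on $\nu$. This proves (a).

### From boxes to the torus

Let $u\le\frac12$. By Jensen's inequality in time, Parseval's identity and (1),
$$\mathbb E_L\sum_\gamma\Big(n_R(\gamma)-\frac{|\gamma|}V\Big)^2\le\frac1V\sum_{k\ne0}|\hat\chi_R(k)|^2\hat\kappa_L(k)\le\frac CV\sum_{k\ne0}\frac{|\hat\chi_R(k)|^2}{\varepsilon(k)}.$$
Since $1/\varepsilon$ is integrable for $d\ge3$, this tends to zero as $L\to\infty$ and then $R\to\infty$. So $\|p^{L,R}-p^L\|_2\to0$ in probability in that double limit, and (b) follows from (a). ∎

## 6. The XY model

Now let $\theta=2$ and $u=\frac12$. Call a stationary link process *Gibbs* if, for each box $B$, the conditional law of $\omega_B$ given the other links is proportional to $2^{\ell_B}\rho_B$. Here $\ell_B$ counts the trajectories that meet $B$. The number of strands that meet $B$ is determined by the other links, so one may equally count only finite loops.

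**Lemma 9.** *Every limit from Section 4 is Gibbs.*

*Proof.* At most $N$ loops meet both a box and its complement. So on the torus, and hence in the limit,
$$\mathbb P(d\omega_{B_n}\mid\text{other links})\le2^N\Phi_n(d\omega_{B_n}),\qquad \Phi_n\propto2^{\#\text{pieces}}\rho_{B_n},\tag{7}$$
where $\Phi_n$ is a probability measure.

Colour all strands white. Colour the finite loops white or black by fair coins. Define $\mathbb Q_n$ by keeping the law of the boundary links, sampling from $\Phi_n$, and colouring all pieces by fair coins. Then $\mathbb P\le4^N\mathbb Q_n$.

The measure $\mathbb Q_n$ is invariant under resampling a box $B$ from $\rho_B\otimes(\text{counting measure})$, normalised. By Lemma 4, so is $\mathbb P$. Restrict to the event that all of $B$ is white. This shows that $2^{-\#\{\text{finite loops meeting }B\}}\,\mathbb P(d\omega_B\mid\text{other links})$ is proportional to $\rho_B$. ∎

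**Theorem 10.** *For each $\beta$, any two thin Gibbs processes have the same law, and this law is ergodic.*

*Proof.* Take independent thin Gibbs processes $\omega,\omega'$, and condition on the invariant $\sigma$-field of the pair. The pair is now ergodic, and its conditional law in a box is still the product of the two Gibbs kernels.

It suffices to show that $\omega$ and $\omega'$ have the same law under this conditioning. The ergodic components of the two independent processes then agree a.s., so they are deterministic and equal.

**Step 1: arrows and defects.** Orient every trajectory of $\omega$ and $\omega'$ by a fair coin. Let $\eta,\eta':\mathbb Z^d\times\mathbb T\to\{\pm1\}$ be the vertical directions, called *arrows*. By (F2) the system remains ergodic.

We also need orientations with defects. Let $\Sigma$ be a finite set of points at a fixed time $t_0$, each declared a source or a sink. Require $\eta$ to point away from sources and towards sinks, and require $\eta'$ to do the opposite. A trajectory meeting $\Sigma$ has at most one such orientation. Give it weight $\frac12$ if it has one, and weight $0$ otherwise. Orient the other trajectories by fair coins. This defines a finite measure $\mu^\Sigma$, and $\mu^\emptyset$ is the original law.

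Let $B$ be a box containing the defects. The Gibbs factor $2^{\ell_B}$ cancels the factors $\frac12$ of the trajectories that meet $B$. Hence
$$\mu^\Sigma=\pi_B(d\zeta)\,\rho_B(d\omega_B)\,\rho_B(d\omega'_B)\otimes(\text{counting measure on compatible arrows in }B).\tag{8}$$
Here $\zeta$ consists of all other links and arrows. The $\sigma$-finite measure $\pi_B$ **does not depend on $\Sigma$**. Explicitly, it is the law of the other links divided by the two Gibbs normalisations, with counting measure on the orientations of the outside arcs attached to $B$, and fair coins elsewhere.

Call a link a *hop* if the arrows change there, and *silent* otherwise. A hop exchanges two opposite arrows and may be a cross or a bar. A silent link is a cross if the two arrows agree and a bar if they differ.

Since $u=\frac12$, silent links have intensity $\beta/2$ whatever the arrows are. Integrating them out of (8) leaves a constant, times a weight $\beta\,dt$ for each hop. Also, given $\eta$, one recovers $\omega$ by choosing the hop types fairly and adding independent Poisson silent links. So it suffices to show that $\eta$ and $\eta'$ have the same law.

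**Step 2: superposition.** Give a point type $\mathsf A$ if $\eta=\eta'$ there, and type $\mathsf D$ otherwise. Let $\bar\omega$ consist of the hops of both $\eta$ and $\eta'$. At each of these, both sites change type. Regard such a link as a cross if the two types just below it differ, and as a bar otherwise.

In the first case, exactly one of $\eta,\eta'$ has opposite arrows, and both are exchanged across the link. In the second case, both have opposite arrows below and above the link, and either one may be the one that hops.

It follows that the trajectories of $\bar\omega$ have constant type and are oriented by $\eta$. This gives a bijection between pairs $(\eta,\eta')$ and oriented, typed link configurations in which the two passages at each link have different types. Defects lie on $\mathsf D$-trajectories.

Reversing a $\mathsf D$-arc exchanges $\eta$ and $\eta'$ along it and moves no link of $\bar\omega$. Using (8) in arbitrarily large boxes, we obtain the following rule for the measures of $(\eta,\eta')$.

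**(R)** *Suppose that an injective measurable map reverses finitely many finite $\mathsf D$-arcs or $\mathsf D$-loops and turns the defects $\Sigma$ into $\Sigma'$. Then it carries $\mu^\Sigma$ on its domain to $\mu^{\Sigma'}$ on its image.*

**Step 3: tolerance and surgery.** Under $\mu^\emptyset$, declare each $\mathsf D$-trajectory white by a fair coin, and erase the orientations of the white ones. Call the resulting decorated configuration $X$. We claim that $X$ is tolerant.

Condition on the links of $\omega$ and $\omega'$ that are not inside $B_n$. Cut $B_n\times\mathbb T$ at the $N$ points where their boundary links attach. By the Gibbs property, $(\omega_{B_n},\eta|_{B_n})$ has density at most $1/\int2^{\ell_{B_n}}d\rho_{B_n}$ with respect to $\rho_{B_n}\otimes(\text{counting measure})$.

Now allow the arrows to jump freely at the cuts. This reference measure then has total mass
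$$\int2^{\#\text{pieces}}\,d\rho_{B_n}\le2^N\int2^{\ell_{B_n}}\,d\rho_{B_n}.$$
Define $\mathbb Q_n$ by keeping the law of the cuts, taking two independent samples of the normalised reference measure, superposing them, and whitening each $\mathsf D$-piece by a fair coin. Then $\mathbb P\le8^N\mathbb Q_n$.

Under $\mathbb Q_n$ every piece can be oriented freely. So $X$ has weight $\beta\,dt$ for each link and $\frac12$ for each non-white $\mathsf D$-piece. This gives (2) uniformly, and Lemma 4 proves the claim.

Lemma 6 remains available for two white strands, with both pairings. To see this, perform the transpositions with bars only. Before each step $yz\to yx$, the two lines above the last bar must have the same type as the line at $x$. If they do not, repeat the bar on $yz$. This closes a small loop and changes their type. Restore the type on $ab$ at the end in the same way. On $vw$, make the connecting loop white and give the other loop type $\mathsf A$. Orient the non-white auxiliary loops arbitrarily.

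**Step 4: the number of $\mathsf D$-strands is $0$ or $\infty$.** This number $K$ is a.s. constant.

*Suppose that $2\le K<\infty$.* Say that an end $(s_1,s_2,\dots)$ *shadows* another end if, for some $r$, the indices $i$ for which $s_i$ is within distance $r$ of the other half-strand have positive upper density. This relation is unaffected by modifications.

Almost surely, no end shadows the opposite end of its own strand. Indeed, consider the event that a segment is within distance $r$ of a segment at least $j$ steps away on the same strand. Its $\hat{\mathbb P}$-measure tends to zero as $j\to\infty$, and hence so do its Birkhoff averages.

On the other hand, Birkhoff's theorem shows that, with positive probability, some $\mathsf D$-end is within bounded distance of the other $\mathsf D$-strands with positive frequency. As $K$ is finite, it shadows one of their ends. With positive probability both strands are white. Surgery then joins these two ends, contradicting (T).

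*Suppose that $K=1$.* Choose $t_0$ so that $(0,t_0)$ lies on the $\mathsf D$-strand with positive probability. All points below are at time $t_0$. The probability that $x$ and $y$ both lie on that strand has positive Cesàro mean.

Reversing the arc between $x$ and $y$ creates one source and one sink. A finite loop cannot carry exactly one defect. So the corresponding measure $\mu^\Sigma$ has mass at most
$$\mathbb P(x\text{ lies on strands of both }\omega\text{ and }\omega')+\mathbb P(x,y\text{ share a trajectory of }\omega\text{ or of }\omega').$$
By (R) and (F2), the first probability is positive.

Now use Cauchy–Schwarz and (F2) twice. We find a two-point set $I$, a constant $c>0$, and arbitrarily large $z$ with the following property. With probability at least $c$, the four points of $I\cup(I+z)$ lie on distinct strands, both in $\omega$ and in $\omega'$. Put sources at $I$ and sinks at $I+z$. This event has $\mu^\Sigma$-mass at least $2^{-8}c$.

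On this event, apply Lemma 6 in $\omega$ and in $\omega'$ to reconnect each strand with two outgoing ends to a strand with two incoming ends. This shows that, outside some box, the configuration agrees with one that has no defects. The defect-free fillings of that box have positive measure. By (8), every $\mu^\emptyset$-almost sure tail property therefore holds $\mu^\Sigma$-almost everywhere on our event. In particular, there is exactly one $\mathsf D$-strand, with one incoming end and one outgoing end.

Sources and sinks alternate along each $\mathsf D$-trajectory, and each such trajectory now carries an even number of them. So we can remove all defects by reversing two disjoint finite arcs. After reversal, each of these arcs runs from a point of $I+z$ to the next marked point, which belongs to $I$. Hence the map is injective.

In its image, one of two things happens. Either a finite $\mathsf D$-loop through $I$ meets $I+z$, or the finite part of the $\mathsf D$-strand between the two points of $I$ meets $I+z$. The $\mu^\emptyset$-probability of this tends to zero as $z\to\infty$. By (R) it is at least $2^{-8}c$, a contradiction.

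**Step 5: the orientations are fair.** Suppose that $K=\infty$. For a directed white strand, let $\varphi$ be the conditional mean, given $X$, of the sign that compares this direction with the erased orientation. By Lemma 5, the two ends of each white strand have opposite values of $\varphi^*$.

By Step 3, an end of one white strand can be joined to *either* end of another. So (T) forces $\varphi=0$.

Now condition on the typed configuration $\bar\omega$ and on the orientations of its $\mathsf A$-trajectories. Consider a nonempty finite product of orientation signs of distinct $\mathsf D$-trajectories. Its conditional mean is zero, for the following reasons.

- If one of the trajectories is a finite loop, this follows from (R). This also covers the case $K=0$.
- Otherwise, restrict to the independent event that the last trajectory is white and the others are not, and use $\varphi=0$.

Thus the $\mathsf D$-orientations are conditionally independent and fair. Reversing all of them preserves the law and exchanges $\eta$ with $\eta'$. ∎

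### Proof of Theorem 2

By Proposition 8, Lemma 9 and Theorem 10, all limits with $\beta_L\to\beta$ have the same ergodic link process. Its strand density $\nu(\beta)$ is deterministic. So Theorem 1(b) gives $p^L\Rightarrow\nu(\beta)W$ along the full sequence.

In particular,
$$\mathbb E_{L,\beta_L}\sum_i(p_i^L)^2\to\nu(\beta)^2/2\qquad\text{whenever }\beta_L\to\beta.$$
Given $\beta_n\to\beta$, choose $L_n\to\infty$ so that the left side at $(L_n,\beta_n)$ is within $1/n$ of $\nu(\beta_n)^2/2$. It follows that $\nu(\beta_n)\to\nu(\beta)$. So $\nu$ is continuous.

It remains to show that $\nu=2m^*$. In a field $h$, a loop has weight $2\cosh(\beta h|\gamma|/2)$. By Jensen's inequality and $\log\cosh a\ge(a-\log2)_+$,
$$\psi(h)-\psi(0)\ge\liminf_L\frac1{\beta V}\,\mathbb E_L\sum_\gamma\log\cosh\frac{\beta h|\gamma|}2\ge\frac{h\nu}2.$$
Thus $2m^*\ge\nu$.

Conversely, by convexity we can choose $h_L\downarrow0$ so slowly that $\liminf\langle S_0^3\rangle_{h_L}\ge m^*$. Take a subsequential limit of the corresponding link processes. Up to an overall constant, their loop weights are $1+e^{-\beta h_L|\gamma|}\in[1,2]$. For the loops inside a fixed box, the product of these weights is $(1+o(1))\,2^{\#\text{loops}}$. So the limit has finite energy and satisfies (7), and it is therefore Gibbs.

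The limit also satisfies (3), with $\kappa(x)=\lim4\langle S^3_0S^3_x\rangle_{h_L}$. Indeed, cutting still cannot decrease weights, since $2\cosh(a+b)\le4\cosh a\cosh b$. The spins of the components are still conditionally independent, and they are asymptotically fair on components of bounded length. So the limit is thin.

By Theorem 10, it is the same process as before. If $\gamma_0$ is the loop through $(0,0)$, then
$$2m^*\le\limsup_L\mathbb E\tanh(\beta h_L|\gamma_0|/2)\le\nu,$$
because loops of bounded length contribute nothing in the limit. ∎

## 7. Proof of Corollary 3

We use the following standard fact. If each part of a $\mathrm{PD}(\vartheta)$ sequence is kept independently with probability $a$, then the total mass kept has law $\mathrm{Beta}(a\vartheta,(1-a)\vartheta)$.

**(i)** The Lee–Yang theorem of [SF] applies to spin-$\frac12$ pair couplings with $J^3\ge|J^1|,|J^2|$. It says that $\operatorname{Tr}e^{-\beta H+z\sum_xS_x^3}\ne0$ when $\operatorname{Re}z\ne0$. Thus $\mathbb E_L\prod_i\cosh(zp_i^L)$ has only imaginary zeros.

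Along a subsequence from Theorem 1, these functions converge locally uniformly to
$$\Phi(z)=\mathbb E\,e^{z\nu(2U-1)},\qquad U\sim\mathrm{Beta}(\vartheta/2,\vartheta/2)\text{ independent of }\nu.$$
By Hurwitz's theorem, $\Phi$ has only imaginary zeros. By the Riemann–Lebesgue lemma, $\Phi(it)\to\mathbb P(\nu=0)$ as $|t|\to\infty$.

Suppose that this probability is positive. Then $\Phi$ has finitely many zeros. Being even and of exponential type, it is a polynomial by Hadamard's theorem. It is bounded on the imaginary axis, so it is constant. Then $\nu=0$ a.s., contrary to the hypothesis.

So $\nu>0$ a.s. in every subsequential limit. It cancels from the ratios $p_i^L/p_1^L$, which proves (i).

**(ii)** Here $\theta=3$ and $\vartheta=\frac32$. By [U, Section 3], $(S^3)^2$ is constant on each loop and vanishes independently with probability $\frac13$.

Let $\chi(\gamma)$ be the fraction of sites that $\gamma$ occupies at time $0$. Theorem 3.4(b) of [U], together with invariance under rotations of time, gives
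$$\mathbb E_L\sum_\gamma\big(\chi(\gamma)-|\gamma|/V\big)^2=O(V^{-1/2}).$$
The observable therefore has the same limit law as $\sum_ip_i^L(\frac13-\xi_i)$, where the $\xi_i$ are independent Bernoulli$(\frac13)$ variables. By Theorem 1(b), this limit is $\nu(\frac13-U)$ with $U\sim\mathrm{Beta}(\frac12,1)$. That is the law of $v_3^2$. ∎
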